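\documentclass[10pt]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{GCCC}{Generalized Cosmetic Crossing Conjecture}
\theoremstyle{definition}
\newtheorem*{df*}{Definition}
\newtheorem*{dfs*}{Definitions}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\x}{\times}
\newcommand{\HFKhat}{\widehat{\mathrm{HFK}}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}

\title{The cosmetic crossing conjecture\\ for bands that change the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

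\begin{document}
\maketitle

\begin{abstract}
Wang proved that full twists of a nontrivial band on a split two-component link produce pairwise distinct knots. We extend this conclusion to every two-component link, provided that at least one of the resulting knots has genus different from that of the link. So any counterexample to the generalized cosmetic crossing conjecture comes from a nonsplit link and a band in the complement of one of its taut Seifert surfaces. When the band raises the genus, we show that even the zero surgeries on the knots are pairwise distinct as oriented manifolds. The proof uses instanton Floer homology to show that a coincidence would give exponentially many flat $\SO(3)$ bundles on a sequence of $4$-manifolds whose representation varieties stabilize.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $L$ be an oriented two-component link in $S^3$, and let $b$ be a band joining its components compatibly with their orientations. Surgery along $b$ turns $L$ into a knot $K_b$, and inserting $n$ full twists in the band gives a knot $K_{b+n}$. Consecutive members of this family differ by a crossing change. Every crossing change of a knot arises in this way, with $L$ the oriented resolution.

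The family is constant if $b$ is \textit{trivial}, meaning that some sphere separates the components of $L$ and cuts $b$ in one arc. Conjecturally, nothing else causes a repetition.

\begin{GCCC}
If $b$ is nontrivial and $m\neq n$, then the oriented knots $K_{b+m}$ and $K_{b+n}$ are not isotopic.
\end{GCCC}

\noindent The case $|m-n|=1$ is Lin's cosmetic crossing conjecture, Problem 1.58 of \cite{Kir97}.

\subsection{Statement of results}

Most work on the conjecture restricts the knot. It holds for the unknot \cite{ST89}, for two-bridge knots \cite{Tor99}, for fibered knots \cite{Kal12}, and for genus one knots with nontrivial Alexander polynomial \cite{Ito22}. Lee \cite{Lee26} recently proved it for knots whose branched double cover is an L-space.

One can instead restrict the link. If the Alexander polynomial $\Delta(L)$ is nonzero, the skein relation distinguishes the knots $K_{b+n}$. Wang \cite{Wan22} proved the conjecture for split links, where $\Delta(L)=0$. Kotelskiy, Lidman, Moore, Watson and Zibrowius \cite{KLMWZ24} reproved his theorem. They also showed, for any link and any nontrivial band, that the knots $K_{b+n}$ with $|n|$ sufficiently large are distinct.

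Our main result applies to every link and all numbers of twists. Define the \textit{genus} of $L$ by
\[
 g(L)=\min_F\bigl(1-\tfrac12\chi(F)\bigr),
\]
where $F$ ranges over the Seifert surfaces of $L$, connected or not. The normalization is chosen so that joining the two boundary circles of a minimizing $F$ by a strip gives a surface of genus $g(L)$.

\begin{thm}\label{thm:main}
Let $b$ be a nontrivial band for a two-component link $L$. Suppose that $L$ is split, or that $g(K_{b+j})\neq g(L)$ for at least one integer $j$. Then the knots $K_{b+n}$, $n\in\Z$, are pairwise distinct as unoriented knots.
\end{thm}

\noindent The split case is Theorem 1.1 of \cite{Wan22}, which we quote. Our contribution is the second case. It shows that for a fixed link, the conjecture can fail only for knots of one genus, and it locates the possible bands.

\begin{cor}\label{cor:taut}
Suppose that $b$ is nontrivial and that $K_{b+m}$ and $K_{b+n}$ are isotopic for some $m\ne n$. Then $L$ is nonsplit and has a taut Seifert surface $F$ that meets $b$ only along its two ends. For every $j$, the union of $F$ and the band with $j$ full twists is a minimal genus Seifert surface for $K_{b+j}$.
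\end{cor}

\begin{rem}
It was known, as a consequence of Gabai's work \cite{Gab87a}, that the band of a cosmetic crossing change lies in a minimal genus Seifert surface of the knot \cite{Kal12,BFKP12}. Corollary~\ref{cor:taut} adds that this surface is still taut after the band is cut.
\end{rem}

The theorem has two halves. The harder one concerns bands that raise the genus. Every link with $\Delta(L)=0$ has such bands, with $g(K_b)$ arbitrarily large (Lemma~\ref{lem:abundant}). For these bands, the skein relations show that the knots $K_{b+n}$ all have the same Alexander polynomial, genus and top knot Floer group. We distinguish their zero surgeries.

\begin{thm}\label{thm:raise}
If $g(K_b)>g(L)$, then the manifolds $S^3_0(K_{b+n})$, $n\in\Z$, are pairwise distinct up to orientation-preserving homeomorphism.
\end{thm}

For bands that lower the genus, knot Floer homology is enough. This half follows quickly from known results on Seifert surfaces and Murasugi sums.

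\begin{thm}\label{thm:lower}
If $g(K_b)<g(L)$, then the vector spaces $\HFKhat(K_{b+n},g(L))$ over $\F_2$, $n\in\Z$, are pairwise distinct as Maslov graded vector spaces.
\end{thm}

Theorem~\ref{thm:raise} is a case of a result about Dehn surgery. Let $Y$ be a \textit{homology $S^1\x S^2$}, that is, a closed connected oriented $3$-manifold with $H_1(Y)\cong\Z$. Write $g(Y)$ for the least genus of a connected surface generating $H_2(Y)$. If $C\subset Y$ is a null-homologous knot with exterior $E$, then $H_2(E)\cong H_2(Y)$. Write $g_0(C)$ for the least genus of a connected surface in the zero surgery on $C$ that represents the image of a generator of $H_2(E)$.

\begin{thm}\label{thm:chain}
Let $g\ge1$, and let $Y_0,\ldots,Y_k$ be homology $S^1\x S^2$'s. Suppose that each $Y_i$ with $i\geq 1$ is obtained by $-1$ surgery on a null-homologous knot $C_i\subset Y_{i-1}$ with $g_0(C_i)<g$. If some $Y_j$ is irreducible and has $g(Y_j)=g$, then $Y_0,\ldots,Y_k$ are pairwise distinct up to orientation-preserving homeomorphism.
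\end{thm}

\begin{cor}\label{cor:surgery}
Let $C$ be a null-homologous knot in an irreducible homology $S^1\x S^2$, denoted $Y$. If $g_0(C)<g(Y)$, then the $1/n$ surgeries on $C$, $n\in\Z$, are pairwise distinct up to orientation-preserving homeomorphism.
\end{cor}

\begin{rem}
With $Y=S^3_0(K)$, the corollary applies to twisting a knot $K$ along an unknot of linking number zero that encloses any number of strands. If $Y$ is fibered and $C$ is a nonseparating curve in a fiber with surface framing zero, the conclusion is closely related to Kotschick's bounds on the commutator length of powers of Dehn twists \cite{Kot04}. Those bounds are the key to Kalfagianni's theorem on fibered knots \cite{Kal12}. Our argument needs no fibration.
\end{rem}

\begin{rem}
The inequality $g_0(C_i)<g$ in Theorem~\ref{thm:chain} cannot be weakened to $g_0(C_i)\le g$. The figure eight knot can be unknotted by changing a crossing of either sign, and in both cases the oriented resolution is a Hopf link. This gives a chain of two $-1$ surgeries from $S^1\x S^2$ through $S^3_0(4_1)$ back to $S^1\x S^2$. Here $g=1$, and $g_0(C_i)\le1$ by Lemma~\ref{lem:lightbulb}.
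\end{rem}

\begin{rem}
We do not prove the full conjecture. Our arguments say nothing when $L$ is nonsplit and $g(K_{b+j})=g(L)$ for all $j$. We also do not extend Wang's statement about half twists. That statement fails for general links: the twist knots arise from one band on the Hopf link by adding half twists, and the unknot occurs twice in this family.
\end{rem}

\subsection{Outline of the arguments}

Let $C$ be a circle linking the band, viewed in $Y=S^3_0(K_b)$. After zero surgery on $C$, a Seifert surface of $L$ can be rerouted to avoid the band without changing its topology. So $g_0(C)\le g(L)$, and this reduces Theorem~\ref{thm:raise} to Theorem~\ref{thm:chain}. The surface is constructed in section~\ref{subsec:lightbulb}.

For Theorem~\ref{thm:chain}, consider the summand of instanton Floer homology that detects genus $g$. It vanishes for the zero surgery on $C_i$, so by Floer's exact triangle the cobordism from $Y_{i-1}$ to $Y_i$ induces an isomorphism on it. There are two versions of the triangle, with different bundles on the zero surgery, and the vanishing holds in both. So the cobordism carries \textit{two} nonisomorphic bundles that induce isomorphisms (section~\ref{subsec:twobundles}).

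If two of the $Y_i$ agree, we obtain a cobordism $V$ from one of them to itself. A stack $V_r$ of $r$ copies of $V$ then carries $2^r$ different bundles, each inducing a map that is not nilpotent. An energy argument shows that all of these bundles are flat. But $V_r$ is built from $2$-handles, so the representation varieties of the $V_r$ form a descending chain of algebraic sets. The chain stabilizes, which bounds the number of flat bundles independently of $r$. These two steps occupy section~\ref{subsec:selfcobordisms}.

The energy argument is a form of the Chern--Simons filtration \cite{Dae20,NST24}, which Daemi, Lidman and Miller Eismeier \cite{DLM24} applied to cosmetic surgery. Lidman \cite{Lid19} used definite self-cobordisms to obstruct cosmetic surgeries, and Agol \cite{Ago22} used real algebraic representation varieties to study self-concordances. The step that appears to be new is to play the two bundles against the stabilization of the representation varieties. It removes the need for any information about $\pi_1(V)$.

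Finally, if $g(K_b)<g(L)$, then $K_{b+n}$ bounds the plumbing of a fixed surface with an $n$-twisted annulus (section~\ref{subsec:plumbing}). The dimension of its knot Floer homology in Alexander grading $g(L)$ determines $|n|$, and the Maslov grading determines the sign of $n$ (section~\ref{subsec:lower}).

\section{Seifert surfaces}

This section contains the topological input. Section~\ref{subsec:lightbulb} concerns bands that raise the genus, and section~\ref{subsec:plumbing} concerns bands that lower it.

\subsection{Preliminaries}

\begin{dfs*}
A \textit{Seifert surface} for an oriented link $J$ is a compact oriented surface with boundary $J$ and no closed components. Let $\chi(J)$ be the largest Euler characteristic of such a surface, and call the surface \textit{taut} if it attains this value. Thus $\chi(K)=1-2g(K)$ for a knot and $\chi(L)=2-2g(L)$ for a two-component link.

A \textit{linking circle} $C$ for a band $b$ is the boundary of a small disc that misses $L$ and cuts across $b$ once. As in \cite{Wan22}, we choose signs so that $1/n$ surgery on $C$ takes $K_b$ to $K_{b+n}$. Then $K_{b+n+1},K_{b+n},L$ are, in this order, the positive crossing, negative crossing and resolution of a skein triple.
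\end{dfs*}

Since $C$ and $K_b$ have linking number zero, $C$ is null-homologous in $S^3_0(K_b)$, with the same Seifert framing as in $S^3$. The result of $1/n$ surgery on $C\subset S^3_0(K_b)$ is $S^3_0(K_{b+n})$.

\begin{thm}[Corollaries 8.2 and 8.3 of \cite{Gab87b}]\label{thm:gabai}
If $K\subset S^3$ is a nontrivial knot, then $S^3_0(K)$ is irreducible and $g(S^3_0(K))=g(K)$.
\end{thm}

\begin{thm}[\cite{ST89,HS00}; see section 4 of \cite{BIRS16}]\label{thm:band}
Let $J'$ be obtained from an oriented link $J\subset S^3$ by surgery along a band compatible with the orientation. If $\chi(J')>\chi(J)$, then $J$ has a taut Seifert surface that contains the band.
\end{thm}

\subsection{A surface in the zero surgery}\label{subsec:lightbulb}

The next lemma is a version of the light bulb trick, which is applied to linking circles in \cite{Tho87,Wan22}. We need to keep track of the homology class of the resulting surface.

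\begin{lem}\label{lem:lightbulb}
A linking circle $C\subset S^3_0(K_b)$ satisfies $g_0(C)\le g(L)$.
\end{lem}

\begin{proof}
Let $F$ be a taut Seifert surface for $L$. Arrange that $F$ and $b$ leave $L$ in opposite directions at the two ends of $b$, and that the interior of $F$ is transverse to the core of $b$. Rotating a collar of $\partial F$ once around a component of $L$ adds one intersection with the core, of whichever sign we choose. So we may assume that the signs of the intersections sum to zero.

Make $b$ narrow. Away from its ends, it has the form $\beta\x[0,1]$ in a cylinder $D\x[0,1]$, where $\beta$ is a short arc at the center of a disc $D$. We may assume that $F$ meets the cylinder in discs $D\x t_1,\ldots,D\x t_k$, where $0<t_1<\cdots<t_k<1$. Take the tubular neighborhood of $C$ to be $A\x[0,t_0]$, where $0<t_0<t_1$ and $A\subset D$ is an annulus surrounding $\beta$.

Choose strictly nested discs $D_1\supset\cdots\supset D_k\supset\beta$ whose boundaries are essential circles in the interior of $A$. For each $i$, remove $D_i\x t_i$ from $F$ and attach the tube $\partial D_i\x[t_0,t_i]$. The $i$th tube passes through the holes made at the levels $t_j<t_i$, and $b$ runs inside all of the tubes. The free ends of the tubes are parallel zero-framed longitudes of $C$. After zero surgery on $C$, cap them with disjoint meridian discs of the surgery solid torus.

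Adding $b$, we obtain an embedded oriented surface $F'$ in $S^3_0(C)$ with boundary $K_b$. Abstractly, $F'$ is $F$ with a strip joining its boundary circles, so it is connected of genus $g(L)$. It meets the core of the surgery solid torus in $k$ points. Their signs are those of the original intersections up to one overall sign, so they sum to zero. Tubing along this core shows that $F'$ is homologous, without changing a collar of its boundary, to a Seifert surface for $K_b$ in $S^3\setminus N(C)$. Hence $F'$ induces the Seifert framing on $K_b$. After zero surgery on $K_b$, it caps off to a closed surface of genus $g(L)$ in the class that defines $g_0(C)$.
\end{proof}

The following lemma is not needed for the proofs. It shows that Theorem~\ref{thm:raise} applies to infinitely many bands on each link left open by the Alexander polynomial.

\begin{lem}\label{lem:abundant}
If $\Delta(L)=0$, then $g(K_b)$ is unbounded as $b$ ranges over the bands for $L$.
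\end{lem}

\begin{proof}
Fix a band $b_0$, and let the ball $B$ be a regular neighborhood of it. Closing up the two arcs of $L\cap B$ gives a two-component unlink for which $b_0$ is trivial. The complement of $B$ is a regular neighborhood of an arc joining the components of this unlink, so every band for the unlink can be isotoped into $B$. Choose $b\subset B$ so that surgery on the unlink gives $J=T_{2,2k+1}\mathbin{\#}-T_{2,2k+1}$, whose standard ribbon disc has a single band.

Apply the skein relation for the Conway polynomial $\nabla$ inside $B$. It expresses the tangle $K_b\cap B$ as $x\,(K_{b_0}\cap B)+y\,(L\cap B)$ for some $x,y\in\Z[z]$. The closure that produces the unlink gives $x=\nabla(J)$. The closure that produces $L$ gives $\nabla(K_b)=\nabla(J)\nabla(K_{b_0})$. This polynomial has degree at least $4k$, so $g(K_b)\ge2k$.
\end{proof}

\subsection{Plumbing with a twisted annulus}\label{subsec:plumbing}

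Let $A_n$ be an unknotted annulus with $n$ full twists. It is taut for $n\ne0$, because its boundary circles then have nonzero linking number. The following observation goes back to \cite{ST89} in the case $n=\pm1$.

\begin{lem}\label{lem:plumbing}
If $g(K_b)<g(L)$, then $L$ has a connected taut Seifert surface $F$ such that, for every $n$, the knot $K_{b+n}$ bounds a plumbing of $F$ and $A_n$.
\end{lem}

\begin{proof}
We have $\chi(K_b)\ge3-2g(L)>\chi(L)$. By Theorem~\ref{thm:band}, the link $L$ has a taut Seifert surface $F$ containing $b$. It is connected because $b$ joins the components of $L$. Push a copy of $b$ off $F$ to the positive side, keeping its ends on $L$, and insert $n$ full twists to obtain a band $b_n$. Then $b\cup b_n$ is a copy of $A_n$, lying in a ball that meets $F$ exactly in the rectangle $b$. So $F\cup b_n$ is the plumbing of $F$ and $A_n$ along $b$, and its boundary is $K_{b+n}$.
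\end{proof}

\section{Instanton Floer homology}

After recalling the results that we use, we prove two facts about self-cobordisms in section~\ref{subsec:selfcobordisms} and construct the two bundles in section~\ref{subsec:twobundles}. Theorems~\ref{thm:chain} and~\ref{thm:raise} follow in section~\ref{subsec:raise}.

\subsection{Preliminaries}\label{subsec:instantonprelim}

\begin{dfs*}
An $\SO(3)$ bundle $P$ over a closed connected oriented $3$-manifold $Y$ is \textit{admissible} if $w_2(P)$ is nonzero on some class in $H_2(Y;\Z)$. A \textit{bundle cobordism} $(W,Q)\colon(Y,P)\to(Y',P')$ is a connected oriented cobordism $W$ with an $\SO(3)$ bundle $Q$, whose restrictions to the two ends are identified with $P$ and $P'$. A bundle is \textit{flat} if it admits a flat connection.
\end{dfs*}

An admissible bundle has an instanton Floer homology $I(Y,P)$. We take complex coefficients and use the determinant-one gauge group; see \cite{Don02,KM10,Sca15}. The chain complex is generated by the critical points of a perturbed Chern--Simons functional $\CS+f$. For small generic $f$, these are finite in number, nondegenerate and irreducible. A bundle cobordism induces a map $I(W,Q)$ by counting perturbed instantons of index zero. These maps are well defined and respect composition, both up to sign.

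Each class $a\in H_2(Y;\Z)$ defines an operator $\mu(a)$ on $I(Y,P)$, linear in $a$ and normalized as in \cite{KM10}. If $a\in H_2(Y)$ and $a'\in H_2(Y')$ are homologous in $W$, then $I(W,Q)\,\mu(a)=\mu(a')\,I(W,Q)$.

\begin{thm}[Corollary 7.2 and Theorem 7.21 of \cite{KM10}; see also section 2 of \cite{BS23}]\label{thm:KM}
Let $R\subset Y$ be a closed connected oriented surface of genus $h\ge1$ on which $w_2(P)$ is nonzero.
\begin{enumerate}
\item Every eigenvalue of $\mu([R])$ on $I(Y,P)$ has absolute value at most $2h-2$.
\item If $Y$ is irreducible and $R$ minimizes genus in its homology class, then $2h-2$ is an eigenvalue.
\end{enumerate}
\end{thm}

\begin{df*}
For $g\ge1$, let $I^g(Y,P,a)$ be the sum of the generalized eigenspaces of $\mu(a)$ whose eigenvalues have absolute value $2g-2$. It is unchanged if $a$ is replaced by $-a$. If $Y$ is a homology $S^1\x S^2$, it has exactly one admissible bundle $P$ up to isomorphism. We then write $I^g(Y)=I^g(Y,P,a)$, where $a$ generates $H_2(Y)$.
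\end{df*}

\begin{lem}\label{lem:vanishing}
Suppose that $w_2(P)$ is nonzero on $a$, and that $a$ is represented by a connected surface of genus $h<g$. Then $I^g(Y,P,a)=0$.
\end{lem}

\begin{proof}
For $h\ge1$ this is Theorem~\ref{thm:KM}(1). If $h=0$, then $P$ is nontrivial on a sphere. So $P$ is not flat, and $I(Y,P)=0$.
\end{proof}

We need Floer's exact triangle together with a description of its bundles. Take a framed knot in a closed connected oriented $3$-manifold $M_0$, with exterior $E$. Let $M_1$ and $M_2$ be the results of $0$ and $1$ surgery with respect to the framing. For $i\in\Z/3$, let $W_i\colon M_i\to M_{i+1}$ be the usual $2$-handle cobordism. In $W_i\cup W_{i+1}$, the cocore of the first handle and the core of the second form a sphere $S_i$ of self-intersection $-1$.

\begin{thm}[Floer; see \cite{BD95}, and Theorem 2.1 and sections 3.3--3.4 of \cite{Sca15}]\label{thm:triangle}
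Fix a closed $1$-manifold $\omega\subset E$ and an index $j\in\Z/3$. For $i\ne j$, let $P_i\to M_i$ be a bundle with $w_2(P_i)$ dual to $\omega$. Let $w_2(P_j)$ be dual to the union of $\omega$ and the core of the solid torus $M_j\setminus E$. Suppose that all three bundles are admissible. Then there are bundle cobordisms $(W_i,Q_i)\colon(M_i,P_i)\to(M_{i+1},P_{i+1})$ with the following properties.
\begin{enumerate}
\item The induced maps form an exact sequence
\[
 \cdots\to I(M_0,P_0)\to I(M_1,P_1)\to I(M_2,P_2)\to I(M_0,P_0)\to\cdots.
\]
\item For each $i$, the bundle $Q_i\cup Q_{i+1}$ is nontrivial on $S_i$.
\end{enumerate}
\end{thm}

\noindent The three choices of $j$ are related by the cyclic symmetry of the triad, as explained after Theorem 2.1 of \cite{Sca15}.

\subsection{Flat bundles on self-cobordisms}\label{subsec:selfcobordisms}

Our first proposition is a standard kind of consequence of the Chern--Simons filtration \cite{Dae20,NST24,DLM24}. We give a direct proof in the setting of admissible bundles.

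\begin{prop}\label{prop:nilpotent}
Let $P\to Y$ be admissible, and let $(V,Q)$ be a bundle cobordism from $(Y,P)$ to itself with $\chi(V)+\sigma(V)=0$. If $Q$ is not flat, then $I(V,Q)$ is nilpotent.
\end{prop}

\begin{proof}
Attach cylindrical ends to $V$ to obtain $V^+$. Fix a metric on $V^+$ that is modeled on the same metric on $Y$ at both ends. Let $V'\subset V^+$ be the union of $V$ and a closed collar of length one in each end. We use the same holonomy perturbation $f$ at both ends, so that $I(V,Q)$ is induced by a chain map $\phi$ from a single complex to itself.

The map $\phi$ counts solutions of an equation $F_A^++p(A)=0$. Outside $V'$, this is the downward gradient flow equation for $\CS+f$. Holonomy perturbations and their gradients are bounded uniformly over all connections, and arbitrarily small ones achieve transversality; see section 5.5 of \cite{Don02} and section 3 of \cite{KM11}. So, given $\delta>0$, we may assume that
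\[
 |f|\le\delta\qquad\text{and}\qquad\|p(A)\|_{L^\infty}\le\delta\quad\text{for all }A.
\]
For a solution $A$ asymptotic to critical points, let
\[
 \kappa(A)=\frac1{8\pi^2}\int_{V^+}\bigl(|F_A^-|^2-|F_A^+|^2\bigr).
\]
This is the Chern--Weil integral, normalized to give $-p_1/4$ on a closed manifold. We scale $\CS$ so that its drop along a cylinder equals the corresponding integral.

\medskip\noindent\textit{Step 1: if $\delta$ is small enough, every such solution has $\kappa(A)>0$.}
The function $\CS+f$ is nonincreasing along each end, so each end contributes at least $-2\delta$ to $\kappa(A)$. On $V'$ we have $|F_A^+|\le\delta$. Therefore
\[
 \kappa(A)\ge\frac1{8\pi^2}\Bigl(\|F_A\|^2_{L^2(V')}-2\delta^2\vol(V')\Bigr)-4\delta.
\]
If the claim failed, there would be perturbations with $\delta_i\to0$ and solutions $A_i$ with $\kappa(A_i)\le0$. Both $\|F_{A_i}\|_{L^2(V')}$ and $\|F^+_{A_i}\|_{L^\infty(V')}$ would then tend to zero. In particular, no curvature concentrates at a point. By Uhlenbeck compactness, a subsequence converges on $V$, after gauge transformations, to a flat connection on $Q$. This contradicts the hypothesis.

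\medskip\noindent\textit{Step 2: for such $\delta$, the map $\phi$ is nilpotent.}
Suppose not. The complex has finitely many generators, so there is a cycle of generators $\alpha_0,\alpha_1,\ldots,\alpha_s=\alpha_0$, with $s\ge1$, such that $\alpha_i$ has nonzero coefficient in $\phi(\alpha_{i-1})$. Choose an index zero solution $A_i$ from $\alpha_{i-1}$ to $\alpha_i$ for each $i$.

Cut off each $A_i$ far along the ends so that it is constant there. This changes neither its index nor $\kappa(A_i)$. Now glue these connections cyclically, using gauge transformations to match their limits. The result is a connection on an $\SO(3)$ bundle over the closed oriented manifold $X$ formed from $s$ copies of $V$ arranged in a circle. The $\alpha_i$ are irreducible and nondegenerate, so the index is additive under this gluing (chapter 3 of \cite{Don02}). The index formula on $X$ gives
\[
 0=\sum_{i=1}^s\ind(A_i)=8\sum_{i=1}^s\kappa(A_i)-\frac32\bigl(\chi(X)+\sigma(X)\bigr).
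\]
By additivity of the Euler characteristic and the signature, $\chi(X)+\sigma(X)=s(\chi(V)+\sigma(V))=0$. So $\sum_i\kappa(A_i)=0$, contradicting Step 1.
\end{proof}

\begin{prop}\label{prop:noether}
Let $V$ be a cobordism from a closed connected $3$-manifold $Y$ to itself that is built from $2$-handles, and let $V_r$ be the composite of $r$ copies of $V$. The number of isomorphism classes of flat $\SO(3)$ bundles on $V_r$ is bounded independently of $r$.
\end{prop}

\begin{proof}
Regard $V_r$ as the first $r$ copies of $V$ in $V_{r+1}$. Since only $2$-handles are attached, the inclusions induce surjections
\[
 \pi_1(Y)\twoheadrightarrow\pi_1(V_1)\twoheadrightarrow\pi_1(V_2)\twoheadrightarrow\cdots.
\]
A choice of $d$ generators of $\pi_1(Y)$ therefore identifies the spaces $\mathcal R_r=\Hom(\pi_1(V_r),\SO(3))$ with a descending chain of real algebraic subsets of $\SO(3)^d$. By the Hilbert basis theorem, the chain is eventually constant. A real algebraic set has finitely many path components (sections 2.4--2.5 of \cite{BCR98}), so the number of path components of $\mathcal R_r$ is bounded. Every flat bundle on $V_r$ comes from a point of $\mathcal R_r$, and points joined by a path give isomorphic bundles.
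\end{proof}

\subsection{Two bundles on the surgery cobordism}\label{subsec:twobundles}

Let $C$ be a null-homologous knot in a homology $S^1\x S^2$, denoted $Y$. Attaching a $2$-handle along $C$ with framing $-1$ gives a cobordism $W\colon Y\to Y'$, and $Y'$ is again a homology $S^1\x S^2$. The intersection form of $W$ is $\langle0\rangle\oplus\langle-1\rangle$, so
\begin{equation}\label{eq:chisigma}
 \chi(W)+\sigma(W)=1-1=0.
\end{equation}
Fix admissible bundles $P\to Y$ and $P'\to Y'$.

\begin{prop}\label{prop:twobundles}
Suppose that $g_0(C)<g$. Then there are two bundle cobordisms $(W,Q^1)$ and $(W,Q^2)$ from $(Y,P)$ to $(Y',P')$ such that
\begin{enumerate}
\item each induces an isomorphism $I^g(Y)\to I^g(Y')$, and
\item $w_2(Q^1)$ and $w_2(Q^2)$ take different values on some class $e\in H_2(W;\Z)$.
\end{enumerate}
\end{prop}

\begin{proof}
Give $C$ the framing $-1$. In the notation of Theorem~\ref{thm:triangle}, we have $M_0=Y$, $M_1=Y'$ and $W_0=W$, while $M_2$ is the zero surgery on $C$. Let $a$ generate $H_2(E)$. Its images generate $H_2(Y)$ and $H_2(Y')$, and its images in the three fillings are homologous in the cobordisms between them. Choose a curve $\omega\subset E$ with $\omega\cdot a$ odd.

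Apply Theorem~\ref{thm:triangle} twice, with $j=1$ and $j=2$, and call the resulting bundles $P_i^j$ and $Q_i^j$. The class $a$ is represented away from the three cores, so every $w_2(P^j_i)$ is nonzero on $a$. Thus all six bundles $P_i^j$ are admissible. In particular, we may identify $P_0^j$ with $P$ and $P_1^j$ with $P'$. Set $Q^j=Q_0^j$.

The maps in each triangle commute with $\mu(a)$, so they restrict to an exact triangle of the summands $I^g$. By Lemma~\ref{lem:vanishing}, we have $I^g(M_2,P_2^j,a)=0$ for both $j$. This proves (1).

For (2), consider the class
\[
 v=w_2(Q_0^1\cup Q_1^1)+w_2(Q_0^2\cup Q_1^2)\in H^2(W_0\cup W_1;\Z/2).
\]
Both bundles are nontrivial on the sphere $S_0$, so $v(S_0)=0$. Let $\Sigma\subset M_2$ be a capped-off Seifert surface for $C$. The classes $w_2(P_2^1)$ and $w_2(P_2^2)$ differ by the dual of the core of $M_2\setminus E$, which meets $\Sigma$ once. So $v(\Sigma)=1$.

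The sphere $S_0$ runs once over the second handle, so it generates $H_2(W_0\cup W_1,W_0)\cong\Z$. Hence $[\Sigma]=e+k[S_0]$ in $H_2(W_0\cup W_1)$ for some $e\in H_2(W_0)$ and $k\in\Z$. It follows that $v(e)=1$.
\end{proof}

\subsection{Distinguishing the zero surgeries}\label{subsec:raise}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
By Theorem~\ref{thm:KM}(2), one of the spaces $I^g(Y_j)$ is nonzero. By Proposition~\ref{prop:twobundles}(1), they are all isomorphic, so they are all nonzero.

Suppose that $Y_m$ and $Y_n$ are orientation-preserving homeomorphic, hence diffeomorphic, for some $m<n$. Put $Y=Y_m$. Compose the $2$-handle cobordisms from $Y_m$ to $Y_n$ and identify the outgoing end with $Y$ by the diffeomorphism. This gives a cobordism $V\colon Y\to Y$ built from $2$-handles, and $\chi(V)+\sigma(V)=0$ by \eqref{eq:chisigma}. The diffeomorphism lifts to the admissible bundles and preserves the generator of $H_2$ up to sign. So it identifies $I^g(Y_n)$ with $I^g(Y)$.

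On the first $2$-handle cobordism, use either of the two bundles from Proposition~\ref{prop:twobundles}. On each of the others, fix one of them. We obtain two bundles $Q^1,Q^2$ on $V$. Each induces an automorphism of $I^g(Y)$, and their second Stiefel--Whitney classes differ on some $e\in H_2(V)$.

For a word $\epsilon\in\{1,2\}^r$, let $Q^\epsilon$ be the bundle on $V_r$ that equals $Q^{\epsilon_i}$ on the $i$th copy of $V$. The values of $w_2(Q^\epsilon)$ on the $r$ copies of $e$ determine $\epsilon$, so these $2^r$ bundles are pairwise nonisomorphic. By the composition law, each $I(V_r,Q^\epsilon)$ restricts to an automorphism of the nonzero space $I^g(Y)$, and so is not nilpotent. Since $\chi(V_r)+\sigma(V_r)=0$, Proposition~\ref{prop:nilpotent} shows that every $Q^\epsilon$ is flat. For large $r$, this contradicts Proposition~\ref{prop:noether}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surgery}]
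Let $Y(n)$ be the $1/n$ surgery on $C$, so that $Y(0)=Y$, and let $C(n)\subset Y(n)$ be the core of the surgery. The knot $C(n)$ is null-homologous and has the same exterior and Seifert longitude as $C$. Thus $g_0(C(n))=g_0(C)$, and $-1$ surgery on $C(n)$ gives $Y(n-1)$. For each $N\geq 1$, apply Theorem~\ref{thm:chain} with $g=g(Y)$ to the chain $Y(N),Y(N-1),\ldots,Y(-N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:raise}]
Since $g(K_b)>g(L)\ge0$, the knot $K_b$ is nontrivial. By Theorem~\ref{thm:gabai}, the manifold $Y=S^3_0(K_b)$ is irreducible and $g(Y)=g(K_b)$. By Lemma~\ref{lem:lightbulb}, a linking circle satisfies $g_0(C)\le g(L)<g(Y)$. The $1/n$ surgery on $C$ is $S^3_0(K_{b+n})$, so Corollary~\ref{cor:surgery} applies.
\end{proof}

\section{Heegaard Floer homology}

We now treat bands that lower the genus, and then complete the proof of Theorem~\ref{thm:main}.

\subsection{Preliminaries}

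For an oriented link $J\subset S^3$, let $\HFKhat_d(J,s)$ be its knot Floer homology \cite{OS04} over $\F_2$ in Maslov grading $d$ and Alexander grading $s$. We use the integer-valued Maslov grading of \cite{OSS15} for links. For a Seifert surface $F$, put $\iota(F)=\frac12(|\partial F|-\chi(F))$, where $|\partial F|$ is the number of boundary circles. If $F$ is taut and bounds a knot or a two-component link $J$, then $\iota(F)=g(J)$.

\begin{thm}[Ni \cite{Ni06a,Ni06b}]\label{thm:ni}
\leavevmode
\begin{enumerate}
\item If $F$ is a taut Seifert surface, then $\iota(F)$ is the largest $s$ for which $\HFKhat(\partial F,s)\ne0$.
\item If $F$ is a Murasugi sum, for example a plumbing, of taut Seifert surfaces $F_1$ and $F_2$, then
\[
 \dim\HFKhat(\partial F,\iota(F))=\dim\HFKhat(\partial F_1,\iota(F_1))\cdot\dim\HFKhat(\partial F_2,\iota(F_2)).
\]
\end{enumerate}
\end{thm}

\begin{thm}[\cite{OS04}; see section 9.1 of \cite{OSS15} for the gradings]\label{thm:skein}
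Let $K_+,K_-,L$ be a skein triple in which $K_\pm$ are knots. For each $s$ there is an exact sequence
\[
 \cdots\to\HFKhat_d(L,s)\to\HFKhat_d(K_+,s)\to\HFKhat_d(K_-,s)\to\HFKhat_{d-1}(L,s)\to\cdots.
\]
\end{thm}

For $n\neq0$, the link $\partial A_n$ is nonsplit and alternating, with Alexander polynomial $\pm n(t^{1/2}-t^{-1/2})$. By \cite{OS03}, the dimensions of its knot Floer groups are the absolute values of the coefficients of $n(t^{1/2}-t^{-1/2})^2$. In particular,
\begin{equation}\label{eq:annulus}
 \dim\HFKhat(\partial A_n,1)=|n|.
\end{equation}

\subsection{Growth under full twists of the band}\label{subsec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $g=g(L)$, and consider the Poincar\'e polynomials
\[
 p(u)=\sum_d u^d\dim\HFKhat_d(L,g),\qquad p_n(u)=\sum_d u^d\dim\HFKhat_d(K_{b+n},g).
\]
Theorem~\ref{thm:ni}(1) gives $p\ne0$ and $p_0=0$. By Lemma~\ref{lem:plumbing}, Theorem~\ref{thm:ni}(2) and \eqref{eq:annulus}, we have $p_n(1)=|n|\,p(1)$ for all $n$.

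Apply Theorem~\ref{thm:skein} to $K_{b+n+1},K_{b+n},L$ with $s=g$. If $n\ge0$, then $p_{n+1}(1)=p_n(1)+p(1)$. So the map into $\HFKhat(L,g)$ vanishes, and $p_{n+1}=p_n+p$. If $n<0$, then $p_n(1)=p_{n+1}(1)+p(1)$. So the map out of $\HFKhat(L,g)$ vanishes, and $p_n=p_{n+1}+u\,p$. Therefore
\[
 p_n(u)=\begin{cases} n\,p(u)& n\ge0,\\ |n|\,u\,p(u)& n<0.\end{cases}
\]
Since $p\neq0$, these Laurent polynomials are pairwise distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $L$ is split, this is Theorem 1.1 of \cite{Wan22}. Otherwise, reindex the family so that $g(K_b)\ne g(L)$. The oriented zero surgery and the bigraded knot Floer homology are both invariants of unoriented knots. So Theorem~\ref{thm:raise} gives the result if $g(K_b)>g(L)$, and Theorem~\ref{thm:lower} gives it if $g(K_b)<g(L)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:taut}]
By Theorem~\ref{thm:main}, the link $L$ is nonsplit and $g(K_{b+j})=g(L)$ for all $j$. In particular, $\chi(L)=\chi(K_b)+1$. View the rectangle $b$ as a band attached to $K_b$ along its long sides, so that surgery along it gives back $L$. By Theorem~\ref{thm:band}, the knot $K_b$ has a taut Seifert surface containing $b$. Removing $b$ leaves a Seifert surface $F$ for $L$ with $\chi(F)=\chi(K_b)+1$, so $F$ is taut. Reattaching the band with $j$ full twists gives a Seifert surface for $K_{b+j}$ of genus $g(L)=g(K_{b+j})$.
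\end{proof}

\end{document}
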